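\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{Birational Calabi--Yau manifolds and ordinary flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

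\begin{abstract}
C.-L.~Wang conjectured that every $K$-equivalence of projective manifolds decomposes into ordinary flops after a symplectic deformation. We disprove this conjecture in every complex dimension $n\ge24$. We show that ordinary and Mukai flops of spin manifolds preserve the parity of all Pontryagin numbers. Using products of Grassmannians, we then construct birational simply connected Calabi--Yau manifolds for which these parities differ.
\end{abstract}

\maketitle

\section{Preliminaries: $K$-equivalence and flops}

Two complex projective manifolds $X_+$ and $X_-$ are \emph{$K$-equivalent} if there are birational morphisms $f_\pm\colon W\to X_\pm$ from a projective manifold $W$ with $f_+^*K_{X_+}=f_-^*K_{X_-}$. By a \emph{Calabi--Yau manifold} we mean a connected projective manifold with trivial canonical bundle. A Calabi--Yau $n$-fold is \emph{strict} if it is simply connected and $h^{i,0}=0$ for $0<i<n$. Calabi--Yau manifolds are spin, and birational Calabi--Yau manifolds are $K$-equivalent.

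The basic examples of $K$-equivalence are ordinary flops and Mukai flops. We define them for smooth manifolds, so that the algebraic, almost complex and symplectic versions are all included.

\begin{construction}[local models]\label{models}
Let $A$ and $B$ be Hermitian vector spaces of dimension $r+1\ge2$. Let $C\subset A\otimes B$ be the cone of decomposable tensors, and let $G$ be the image of $U(A)\times U(B)$ in $U(A\otimes B)$. Denote by $L_+$ and $L_-$ the total spaces of the bundles
\[
  \OO(-1)\otimes B\to\PP(A),\qquad A\otimes\OO(-1)\to\PP(B).
\]
Both map onto $C$, isomorphically away from the zero sections. They have complex dimension $d=2r+1$, and $\det\T L_\pm$ is the product line bundle on which $G$ acts by the character $\delta=\det A\otimes\det B$. This is the \emph{ordinary model}.

For the \emph{Mukai model}, take $r\ge2$ and $B=A^*$. Replace $G$ by its subgroup $PU(A)\times U(1)$, acting on $A\otimes A^*$ by conjugation and by scalars, and let $\lambda$ be the standard character of the second factor. Replace $C$ and $L_\pm$ by the zero sets of the trace. Then $L_\pm$ are the cotangent bundles of $\PP(A)$ and $\PP(A^*)$, and we have $d=2r$ and $\delta=\lambda^r$.

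In both models, blowing up the zero section of $L_+$ or of $L_-$ gives the total space $\widetilde L$ of $\OO(-1)\to\PP(C)$. Let $D_\pm\subset L_\pm$ and $\widetilde D\subset\widetilde L$ be the preimages of the unit ball of $A\otimes B$. These three disc bundles have the same boundary.
\end{construction}

\begin{construction}[flops]\label{flop}
Fix one of the models, and a principal $G$-bundle over a closed smooth manifold $Z$ of even dimension. For a $G$-space $K$, write $K_Z\to Z$ for the associated bundle. Put $P_+=\PP(A)_Z$ and $P_-=\PP(B)_Z$.

Let $X_\pm$ be closed smooth manifolds containing $P_\pm$ with normal bundles $(L_\pm)_Z$. The blow-up $\widetilde X_\pm$ is obtained by replacing the tubular neighbourhood $(D_\pm)_Z$ with $\widetilde D_Z$. We say that $X_+$ and $X_-$ are \emph{related by a flop} (ordinary or Mukai, according to the model) if there is a diffeomorphism $\widetilde X_+\cong\widetilde X_-$ which is the identity on the exceptional divisor $\PP(C)_Z$. Blowing up preserves fundamental groups, so a flop identifies $H^1(X_+;\Z)$ with $H^1(X_-;\Z)$.
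\end{construction}

In algebraic geometry the centre of an ordinary flop is a $\C P^r$-bundle whose normal bundle restricts to $\OO(-1)^{\oplus(r+1)}$ on each fibre; for a Mukai flop the restriction is $\T^*\C P^r$. The flop blows up the centre and contracts the exceptional divisor in the other direction, see \cite[\S4.2]{wang02} and~\cite{l-l-w10}. In each case $G$ is a maximal compact subgroup of the automorphism group of the fibre together with this vector bundle. Hence algebraic flops are flops in the sense of Construction~\ref{flop}. The $\C P^r$-bundle need not be the projectivisation of a vector bundle.

The following is Conjecture~IV in Wang's list of main conjectures on $K$-equivalence.

\begin{conjecture}[Wang {\cite[\S4.3]{wang02}, \cite{wang03}}]\label{conj}
After a symplectic deformation, any $K$-equivalence of projective manifolds decomposes into finitely many ordinary flops.
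\end{conjecture}

A symplectic deformation changes the almost complex structure and keeps the smooth manifold. Define a \emph{flop chain} to be a finite sequence of closed manifolds in which any two consecutive terms are diffeomorphic or related by an ordinary or Mukai flop. Conjecture~\ref{conj} implies that $K$-equivalent manifolds are always joined by a flop chain. It is this weaker statement that we disprove, in Theorems~\ref{main} and~\ref{alldim}.

The conjecture holds for threefolds \cite[\S4.1]{wang02}. In higher dimensions it is supported by the deformation equivalence of birational hyperk\"ahler manifolds~\cite{huyb99}, and by the work of Fu and Wang on stratified Mukai flops~\cite{fu-wa08}. Building on Totaro's description of the kernel of the elliptic genus~\cite{tota00}, Wang~\cite{wang03} proved that it holds up to bordism, that is, in $\varOmega^U\otimes\Q$. Invariance of motives and of quantum cohomology under ordinary flops was established in \cite{l-l-w10,l-l-q-w}. In the negative direction, Fujino and Sato~\cite{fu-sa26} recently found birational smooth minimal fourfolds which are not connected by elementary flops through smooth projective varieties. Their theorem does not allow for deformations.

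Our obstruction is the parity of a Pontryagin number. Recall that $p_i\equiv w_{2i}^2\pmod2$, so that $p_i\equiv c_i^2\pmod 2$ on a complex manifold. For a closed manifold $X$, let $J=J(X)$ be the ideal of $H^{\mathrm{even}}(X;\Z)$ generated by $2$ and $H^2(X;\Z)$. On a spin manifold, Chern classes are only needed modulo this ideal.

\begin{lemma}\label{squares}
Let $X$ be a closed spin manifold of dimension $4l$, and let $\alpha,\beta\in H^{2l}(X;\Z)$ be congruent modulo $J$. Then
\[
  \langle\alpha^2,[X]\rangle\equiv\langle\beta^2,[X]\rangle\pmod2.
\]
\end{lemma}
\begin{proof}
Write $\alpha-\beta=2\gamma+\sum x_iy_i$ with $x_i\in H^2(X;\Z)$. As $Sq^1$ vanishes on integral classes, the Cartan formula gives, modulo $2$,
\[
  \alpha^2-\beta^2=\sum x_i^2y_i^2=\sum Sq^2(x_iy_i^2).
\]
The operation $Sq^2$ into the top degree is multiplication by the Wu class $w_2+w_1^2$, which is zero.
\end{proof}

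\section{Pontryagin numbers and flops of spin manifolds}

Totaro observed that oriented \emph{real} flops preserve all Pontryagin numbers, whereas complex flops do not \cite[\S5]{tota02}. Here we prove an analogue modulo $2$ for complex flops, with spin structures in place of orientations.

As in~\cite{tota00}, we first replace a flop by a fibre bundle. Consider the closed $G$-manifold $F=D_+\cup_\partial(-D_-)$ of real dimension $2d$, and put $M=F_Z$. Let $x=c_1(\delta)\in H^2(BG;\Z)$. We use the same letters for classes on $BG$ and for their pullbacks to $Z$ and $M$.

\begin{lemma}\label{difference}
Let $X_+$ and $X_-$ be related by a flop, and let $X_+$ be spin.
\begin{itemize}
\item[(a)] The manifold $X_-$ is spin, $Z$ is orientable, and $w_2(Z)=x\bmod2$.
\item[(b)] Let $f_\pm\colon X_\pm\to T^m$ be maps to a torus which induce the same homomorphism on $H^1(\,\cdot\,;\Z)$. Then there is a map $f\colon M\to T^m$, factoring through $Z$, such that
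\[
  [X_+,f_+]+[X_-,f_-]=[M,f]
\]
in the unoriented bordism group of $T^m$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The submanifold $P_-$ has real codimension at least $4$. Hence restriction to $X_-\setminus P_-\cong X_+\setminus P_+$ is injective on $H^i(X_-;\Z/2)$ for $i\le2$, and $X_-$ is spin. Let $q\colon P_+\to Z$ be the projection. The bundle $\T X_+|_{P_+}$ is the sum of $q^*\T Z$ and a complex bundle with first Chern class $q^*x$. The fibre of $q$ is simply connected, so $q^*$ is injective on $H^i(Z;\Z/2)$ for $i\le2$. The claims about $Z$ follow.

(b) Up to homotopy, the restrictions of $f_\pm$ to $P_\pm$ factor through maps $Z\to T^m$. These two maps are homotopic, since they become so on $\PP(C)_Z$ and $H^1(Z;\Z)$ injects into $H^1(\PP(C)_Z;\Z)$. We may therefore assume that on $(D_\pm)_Z$ both maps are induced by one map $Z\to T^m$.

For three compact manifolds over $T^m$ with a common boundary we have the relation
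\[
  [W_1\cup_\partial W_2]+[W_2\cup_\partial W_3]=[W_1\cup_\partial W_3].
\]
It gives $[X_\pm]+[\widetilde X_\pm]=[(D_\pm\cup_\partial\widetilde D)_Z]$. Add these two identities, cancel $[\widetilde X_+]=[\widetilde X_-]$, and apply the relation once more.
\end{proof}

We use the complexified $KO$-Pontryagin classes of Anderson, Brown and Peterson~\cite{a-b-p66}. Let $\eta$ be an oriented real bundle of even rank, and write formally $\eta\otimes\C=\sum(\ell_i+\ell_i^{-1})$. Then $\pi^j(\eta)$ is the $j$th elementary symmetric function of the elements $\ell_i+\ell_i^{-1}-2$. It is an integral combination of exterior powers of $\eta\otimes\C$, so it is also defined in equivariant $K$-theory. The series $\pi_t=\sum\pi^jt^j$ takes direct sums to products. The class $\ch\pi^j(\eta)$ has components only in degrees divisible by $4$, and
\begin{equation}\label{chpi}
  \ch\pi^j(\eta)=p_j(\eta)+\text{terms of higher degree}.
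\end{equation}
Denote by $\theta\mapsto\bar\theta$ the automorphism of the ring $\prod_iH^{2i}(BG;\Q)$ which acts on $H^{2i}$ by $(-1)^i$, and by $\int_F$ the equivariant integral with values in this ring. Let $R(G)$ be the complex representation ring.

\begin{lemma}\label{fibre}
Let $\beta\in K_G(F)$ be an integral polynomial in the classes $\pi^j(\T F)$. Then there is $\sigma\in R(G)$ such that
\[
  \int_F\ch(\beta)\widehat A(\T F)=\theta+(-1)^d\bar\theta,
  \qquad\text{where }\theta=e^{-x/2}\ch\sigma.
\]
\end{lemma}
\begin{proof}
\textbf{I.} \emph{The ordinary model.}
The bundles $\T D_+$ and $\T D_-$ are identified along the common boundary, so they glue to a complex $G$-bundle $\tau$ on $F$. The gluing which defines $\T F$ differs by the reflection in the normal direction, whence $\T F\oplus\underline{\mathbb R}\cong\tau\oplus\underline{\mathbb R}$ equivariantly. The equivariant class $c_1(\tau)$ restricts to $x$ on both $D_+$ and $D_-$. Their common boundary is simply connected and $G$ is connected, so $H^1_G(\partial D_+;\Q)=0$. By the Mayer--Vietoris sequence, $c_1(\tau)=x$ in $H^2_G(F;\Q)$. Hence $\td(\tau)=e^{x/2}\widehat A(\T F)$.

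Let $\rho\in R(G)$ be the equivariant index of the $\mathrm{Spin}^c$ Dirac operator of the stably complex manifold $F$, twisted by $\beta$. The index theorem~\cite{at-si} states that $\ch\rho=\int_F\ch(\beta)\td(\tau)$, that is,
\[
  \int_F\ch(\beta)\widehat A(\T F)=e^{-x/2}\ch\rho.
\]
As $d$ is odd, the left hand side has components only in degrees congruent to $2$ modulo $4$. Applying the bar automorphism we obtain $e^{x/2}\ch\rho^*=-e^{-x/2}\ch\rho$. The Chern character is injective on the representation ring of a compact connected group, so
\[
  \delta\rho^*=-\rho.
\]
The involution $\rho\mapsto\delta\rho^*$ permutes the irreducible representations, which form a basis of $R(G)$. Therefore $\rho$ has coefficient zero at each fixed basis element, and opposite coefficients at any two interchanged ones. Choosing one element from each pair, we write $\rho=\sigma-\delta\sigma^*$. This gives $e^{-x/2}\ch\rho=\theta-\bar\theta$.

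The same argument applies to any closed connected subgroup of $G$, and to any equivariant class $\beta$ whose Chern character has components only in degrees divisible by~$4$.

\smallskip
\noindent\textbf{II.} \emph{The Mukai model.}
Let $F'$ be the manifold of the ordinary model with $B=A^*$, with the action of $G=PU(A)\times U(1)$. Its character is $\delta'=\lambda^{r+1}$. Put $y=c_1(\lambda)$, so that $x=ry$.

The trace is linear and surjective on the fibres of the two vector bundles of the ordinary model. After rescaling it to be radially constant near the boundary of the disc bundles, we obtain an equivariant section of the product bundle $\lambda$ over $F'$ which vanishes transversally along $F$. In particular, $\pi_t(\T F)$ is the restriction of $\pi_t(\T F')/\pi_t(\lambda)$. So $\beta$ extends to a class $\beta'\in K_G(F')$ to which case~I applies, and for some $\sigma'\in R(G)$ we get
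\[
  \int_F\ch(\beta)\widehat A(\T F)
  =(e^{y/2}-e^{-y/2})\int_{F'}\ch(\beta')\widehat A(\T F')
  =(e^{y/2}-e^{-y/2})(\theta'-\bar\theta'),
\]
where $\theta'=e^{-(r+1)y/2}\ch\sigma'$. The right hand side equals $\theta+\bar\theta$ for
\[
  \theta=(e^{y/2}-e^{-y/2})\theta'=e^{-x/2}\ch\bigl((1-\lambda^{-1})\sigma'\bigr).\qedhere
\]
\end{proof}

\begin{theorem}\label{parity}
Let $X_+$ and $X_-$ be related by an ordinary or Mukai flop, and let $X_+$ be spin. Then $X_-$ is spin, and the Pontryagin numbers of $X_+$ and $X_-$ are congruent modulo $2$. More generally,
\[
  \langle P\xi,[X_+]\rangle\equiv\langle P\xi,[X_-]\rangle\pmod2
\]
for any integral polynomial $P$ in the Pontryagin classes and any product $\xi$ of $m\ge0$ classes from $H^1(X_+;\Z)=H^1(X_-;\Z)$.
\end{theorem}
\begin{proof}
We may assume that $P$ is homogeneous and $\deg P+m=\dim Z+2d$; in particular, $m$ is even. Modulo $2$, the numbers in question are Stiefel--Whitney numbers of maps to $T^m$. By Lemma~\ref{difference}, it is enough to show that $\langle P\xi,[M]\rangle$ is even, where $M$ is oriented and $\xi$ is now pulled back from $H^m(T^m;\Z)$ along a map $Z\to T^m$. By Bott periodicity, $\xi=\ch\zeta$ for some $\zeta\in K(Z)$.

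Substitute $\pi^j(\T M)$ for $p_j$ in $P$, and call the result $\varXi\in K(M)$. Since $\T M$ is the sum of $(\T F)_Z$ and the pullback of $\T Z$, we can write $\varXi=\sum_i\alpha_i\beta_i$. Here $\alpha_i$ and $\beta_i$ are integral polynomials in the classes $\pi^j(\T Z)$ and $\pi^j(\T F)$, respectively. Let $\sigma_i$ and $\theta_i$ be given by Lemma~\ref{fibre} for $\beta_i$. Using~\eqref{chpi} and integrating along the fibre, we find
\begin{align*}
  \langle P\xi,[M]\rangle
  &=\bigl\langle\ch(\varXi)\widehat A(\T M)\xi,[M]\bigr\rangle\\
  &=\sum_i\bigl\langle\ch(\alpha_i)\widehat A(\T Z)\xi\,
    \bigl(\theta_i+(-1)^d\bar\theta_i\bigr),[Z]\bigr\rangle.
\end{align*}
Only the components of $\theta_i$ of degree congruent to $\dim Z-m\equiv2d$ modulo $4$ contribute. On these components $(-1)^d\bar\theta_i=\theta_i$. Hence
\[
  \langle P\xi,[M]\rangle
  =2\sum_i\bigl\langle\ch(\alpha_i\zeta\sigma_i)\,e^{-x/2}\widehat A(\T Z),[Z]\bigr\rangle.
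\]
The integrality theorem of Atiyah and Hirzebruch~\cite{at-hi59} states that $\langle\ch(\gamma)e^{c/2}\widehat A(\T Z),[Z]\rangle$ is an integer whenever $\gamma\in K(Z)$ and $c$ is an integral lift of $w_2(Z)$. By Lemma~\ref{difference}~(a), it applies to each summand with $c=-x$.
\end{proof}

\section{Calabi--Yau counterexamples to the decomposition conjecture}

We now need Calabi--Yau manifolds with an odd Pontryagin number. We follow the method by which Limonchenko, L\"u and Panov~\cite{l-l-p18} found generators of $\varOmega^{SU}[\frac12]$. They evaluate a Newton class on an anticanonical hypersurface in a product of projective spaces. The factors are chosen so small that their own Newton classes vanish. What remains is a multiple of a multinomial coefficient, whose divisibility can be controlled.

For the hypersurfaces of~\cite{l-l-p18}, all Chern classes of positive degree lie in $J$, so all Pontryagin numbers are even by Lemma~\ref{squares}. We therefore replace line bundles by bundles of rank $2$, and projective spaces by Fano submanifolds of Grassmannians. We write $\U$ for the tautological subbundle on a Grassmannian of $2$-planes, and $\OO(1)=\det\U^*$.

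\begin{construction}\label{pair}
For an integer $a\ge2$, let $Y_a\subset\Gr(2,2a+3)$ be the zero locus of a general section of $\U^*(a)$. As $\det\U^*(a)=\OO(2a+1)$, this is a Fano manifold of dimension $4a$ with anticanonical bundle $\OO(2)$.

Given $a,b\ge2$, put $Y=Y_a\times Y_b$. Let $\U_1$, $\U_2$ be the tautological bundles of the factors, and let $\E=\U_1^*\oplus\U_2^*$. Then $\det\T Y=(\det\E)^2$. General linear maps $\varphi_1\colon\C^4\to(\C^{2a+3})^*$ and $\varphi_2\colon\C^4\to(\C^{2b+3})^*$ define a homomorphism $\varphi\colon\OO^{\oplus4}\to\E$ of bundles of rank $4$ on $Y$. Let $V_+=Y\times\Gr(2,4)$, and let $V_-\to Y$ be the bundle of $2$-planes in $\E^*$. Define
\[
  N_+=\{(y,U)\in V_+\colon U\subset\ker\varphi_y\},\qquad
  N_-=\{(y,U)\in V_-\colon U\subset\ker\varphi_y^*\}.
\]
On $V_\pm$ we write $\U$ for the bundle with fibre $U$.
\end{construction}

Thus $N_+$ and $N_-$ are the two standard resolutions of the locus where $\varphi$ has rank at most $2$. Degeneracy loci of this type were studied by Gulliksen and Neg\aa rd~\cite{gu-ne72}. To establish the properties of $N_\pm$ we use three known results.

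\begin{itemize}
\item[(B)] (Bott~\cite{bott57}.) The Schur power $\varSigma^{(l_1,l_2)}\U$ on $\Gr(2,v)$, where $l_1\ge l_2$, has no cohomology if $1\le l_1\le v-2$ or $2\le l_2\le v-1$.
\item[(L)] (Lefschetz theorem, see~\cite{okon87}.) Let $W_0$ be the zero set of a section of an ample globally generated bundle of rank $e$ on a projective manifold $W$. Then the pair $(W,W_0)$ is $(\dim_\C W-e)$-connected.
\item[(N)] (Nori \cite[Lemma~1.5]{nori83}.) Let $f\colon W\to W'$ be a morphism of connected smooth varieties with connected general fibre $W_0$. If $f$ is a submersion at some point of every fibre, then $\pi_1(W_0)\to\pi_1(W)\to\pi_1(W')$ is exact.
\end{itemize}

\begin{proposition}\label{CY}
The varieties $N_+$ and $N_-$ are birational strict Calabi--Yau manifolds of complex dimension $n=4(a+b-1)$.
\end{proposition}
\begin{proof}
\textbf{I.} \emph{Smoothness and the canonical bundle.}
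The varieties $N_+$ and $N_-$ are the zero loci of the sections of $\U^*\otimes\E$ and $(\U^*)^{\oplus4}$ defined by $\varphi$. As $\varphi_1$ and $\varphi_2$ vary, these sections generate the bundles. So for a general choice $N_\pm$ are smooth of pure codimension $8$ in $V_\pm$, that is, of dimension $n$. In $K$-theory we have
\begin{equation}\label{tangent}
\begin{aligned}
  \T N_+&=\T Y+4\,\U^*-\U^*\otimes\U-\U^*\otimes\E,\\
  \T N_-&=\T Y+\U^*\otimes\E^*-\U^*\otimes\U-4\,\U^*.
\end{aligned}
\end{equation}
Taking determinants and using $\det\T Y=(\det\E)^2$, we see that both canonical bundles are trivial.

\smallskip
\noindent\textbf{II.} \emph{The cohomology of $\OO_{N_+}$.}
The manifold $Y_a$ is connected by (L). The bundle $\OO(-1)$ on $Y_a$ is acyclic by the Kodaira vanishing theorem and Serre duality. The bundle $\U$ on $Y_a$ is acyclic too. Indeed, its Koszul resolution on $\Gr(2,2a+3)$ consists of the Schur powers of weights
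\[
  (1,0),\quad(a+2,a),\quad(a+1,a+1),\quad(2a+2,2a+1),
\]
and (B) applies to each of them. The same holds on $Y_b$.

The terms of the Koszul resolution of $\OO_{N_+}$ on $V_+$ are
\[
  \varLambda^i(\U\otimes\E^*)=\bigoplus_{l}\varSigma^l\U\otimes\varSigma^{l'}\E^*,
\]
where $l=(l_1,l_2)$ runs over the partitions of $i$ with $l_1\le4$, and $l'$ is the transposed partition. By (B) for $\Gr(2,4)$, the only partitions which can contribute to cohomology are $(0,0)$, $(4,4)$ and
\[
  (3,0),\quad(3,1),\quad(4,0),\quad(4,1).
\]
For the last four, $\varSigma^{l'}\E^*$ is a direct summand of $\varLambda^3\E^*$, of $\E^*\otimes\varLambda^3\E^*$ or of $\E^*\otimes\varLambda^4\E^*$. On $Y_a\times Y_b$ we have
\[
  \varLambda^3\E^*=\bigl(\U\boxtimes\OO(-1)\bigr)\oplus\bigl(\OO(-1)\boxtimes\U\bigr),
  \qquad\varLambda^4\E^*=\OO(-1)\boxtimes\OO(-1).
\]
Tensoring with $\U_1$ or $\U_2$ changes only one factor of an external product. So in every summand one factor is acyclic, and these four partitions do not contribute.

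The remaining partitions give $\OO_{V_+}$ for $i=0$ and the canonical bundle of $V_+$ for $i=8$. As $V_+$ is a Fano manifold of dimension $n+8$, we conclude that $H^i(N_+,\OO)$ is $\C$ for $i=0,n$ and is zero otherwise. In particular, $N_+$ is nonempty and connected.

\smallskip
\noindent\textbf{III.} \emph{The fundamental group of $N_+$.}
Consider the projection $f\colon N_+\to\Gr(2,4)$. The maps $\varphi_i$ are injective, and the fibre of $f$ over $U$ is $W_1(U)\times W_2(U)$, where
\[
  W_1(U)=Y_a\cap\Gr\bigl(2,\varphi_1(U)^\perp\bigr)
\]
and $W_2(U)$ is defined similarly. Thus $W_1(U)$ is the zero set of a section of the ample globally generated bundle $\U^*(a)$ on a Grassmannian of dimension $4a-2$. It is nonempty, connected and simply connected by (L), and its dimension is at least $4a-4\ge4$.

The pairs $(U,y)$ with $y\in\Gr(2,\varphi_1(U)^\perp)$ form a variety of dimension $4a+2$. Call such a pair bad if the section defining $Y_a$, restricted to $\Gr(2,\varphi_1(U)^\perp)$, has a non-transversal zero at $y$. The sections of $\U^*(a)$ generate its $1$-jets, so this is a condition of codimension $2+(4a-3)$ on the section. For a general section, the bad pairs therefore form a set of dimension at most $3$. Hence every $W_1(U)$ contains a transversal zero, and so does every $W_2(U)$. At the corresponding point of the fibre, $f$ is a submersion. Now (N) shows that $N_+$ is simply connected.

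\smallskip
\noindent\textbf{IV.} \emph{Birationality.}
The locus in $Y$ where $\varphi$ has rank $j$ is empty or smooth of codimension $(4-j)^2$. Both $N_+$ and $N_-$ map isomorphically onto the locus of rank $2$ over that locus. Their fibres over the loci of rank $1$ and $0$ are $\C P^2$ and $\Gr(2,4)$, so the preimages of these loci have dimension at most $n-3$ and $n-8$. Hence $N_+$ and $N_-$ have isomorphic dense open subsets. The remaining claims about $N_-$ follow, since $\pi_1$ and $h^{i,0}$ are birational invariants.
\end{proof}

Let $s_j$ be the Newton polynomial which expresses the $j$th power sum through the elementary symmetric functions. For a compact complex manifold $X$ of dimension $8k$ and for $1\le j\le k$, define the Pontryagin number
\begin{equation}\label{mu}
  \mu_j(X):=\bigl\langle s_j(p_4,p_8,\ldots,p_{4j})\,p_4^{\,k-j},[X]\bigr\rangle.
\end{equation}

\begin{lemma}\label{binomial}
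Let $a\ge2$ be even, let $b\ge3$ be odd, and write $a+b=2k+1$, so that $n=8k$. If $a<2j\le2k$, then
\[
  \mu_j(N_+)\equiv0,\qquad\mu_j(N_-)\equiv\binom{2j+1}{a}\pmod2.
\]
\end{lemma}
\begin{proof}
Put $q_i=s_i(c_4,c_8,\ldots,c_{4i})$. As $p_i\equiv c_i^2\pmod 2$, we have
\begin{equation}\label{musq}
  \mu_j(N_\pm)\equiv\bigl\langle(q_jq_1^{k-j})^2,[N_\pm]\bigr\rangle\pmod2.
\end{equation}
By Lemma~\ref{squares}, it suffices to know the classes $q_i$ modulo $J$.

Let $\eta$, $\eta'$ be complex bundles of rank $2$ with second Chern classes $\varepsilon$, $\varepsilon'$. Modulo $J$, the class $c(\eta)\equiv1+\varepsilon$ is unchanged by dualising and by tensoring with line bundles. Setting the first Chern classes to zero in the formula for a tensor product gives
\[
  c(\eta\otimes\eta')\equiv1+2(\varepsilon+\varepsilon')+(\varepsilon-\varepsilon')^2
  \equiv1+\varepsilon^2+\varepsilon'^2\pmod J.
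\]
In particular, $c(\eta^*\otimes\eta)\equiv1$. Introduce the classes
\[
  e_i=c_2(\U_i),\quad t_i=e_i^2,\qquad e=c_2(\U),\quad u=e^2.
\]
From $\T Y_a=(2a+3)\,\U_1^*-\U_1^*\otimes\U_1-\U_1^*(a)$ we get $c(\T Y_a)\equiv(1+t_1)^{a+1}$, and similarly for $Y_b$. Now \eqref{tangent} gives
\[
  c(\T N_\pm)\equiv(1+t_1)^{a+1}(1+t_2)^{b+1}
  \left(\frac{(1+u)^2}{(1+u+t_1)(1+u+t_2)}\right)^{\pm1}\pmod J.
\]
The classes $t_1,t_2,u$ have the same degree as $c_4$. Since $a$ is even and $b$ is odd, on both manifolds we obtain
\begin{equation}\label{qi}
  q_i\equiv t_1^i+(u+t_1)^i+(u+t_2)^i\pmod J.
\end{equation}
Also, $t_1^{a+1}=t_2^{b+1}=0$ for dimensional reasons.

On $N_+$ we have $u^2=0$, as $u$ comes from the top cohomology of $\Gr(2,4)$. So the square of the right hand side of \eqref{qi} equals $t_2^{2i}$ modulo $2$. By \eqref{musq}, $\mu_j(N_+)\equiv\langle t_2^{2k},[N_+]\rangle$. This is zero, because $2k>b$.

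On $V_-$ the quotient $\E^*/\U$ has rank $2$. The Whitney formula for $\U\subset\E^*$ gives
\begin{equation}\label{whitney}
  e^2\equiv e(e_1+e_2)+e_1e_2\pmod{J(V_-)}.
\end{equation}
Squaring, we get $(u+t_1)(u+t_2)\in J$. Hence \eqref{qi} becomes $q_i\equiv t_1^i+(t_1+t_2)^i$ on $N_-$, and
\[
  q_jq_1^{k-j}\equiv R:=\bigl(t_1^j+(t_1+t_2)^j\bigr)t_2^{k-j}\pmod J.
\]
The submanifold $N_-\subset V_-$ is dual to $e^4$. The manifold $V_-$ is spin, as $c_1(V_-)=4c_1(\U^*)$. We apply Lemma~\ref{squares} first to $N_-$ and then to $V_-$, using \eqref{whitney}:
\begin{align*}
  \mu_j(N_-)&\equiv\langle R^2,[N_-]\rangle=\langle(Re^2)^2,[V_-]\rangle\\
  &\equiv\bigl\langle R^2\bigl(e^2(t_1+t_2)+t_1t_2\bigr),[V_-]\bigr\rangle
  =\langle R^2(t_1+t_2),[Y]\rangle\pmod2.
\end{align*}
The last equality holds because $R$, $t_1$, $t_2$ come from $Y$, and $e^2$ evaluates to $1$ on the fibre $\Gr(2,4)$. As $2j>a$, we have $t_1^{2j}=0$, and therefore
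\[
  \mu_j(N_-)\equiv\bigl\langle(t_1+t_2)^{2j+1}t_2^{2k-2j},[Y]\bigr\rangle
  =\binom{2j+1}{a}\langle t_1^a,[Y_a]\rangle\langle t_2^b,[Y_b]\rangle.
\]
Finally, $Y_a$ is dual to $c_2(\U_1^*(a))=e_1+a(a+1)c_1(\U_1)^2$, so
\[
  \langle t_1^a,[Y_a]\rangle\equiv\langle e_1^{2a+1},[\Gr(2,2a+3)]\rangle=1\pmod2.
\]
The same holds for $Y_b$.
\end{proof}

Combining these results, we obtain the main theorem.

\begin{theorem}\label{main}
For every $k\ge3$ there are birational strict Calabi--Yau manifolds $N_+$ and $N_-$ of complex dimension $8k$ which are not joined by any flop chain. In particular, Conjecture~\ref{conj} is false.
\end{theorem}
\begin{proof}
Take $a=2$ and $b=2k-1$ in Construction~\ref{pair}. By Proposition~\ref{CY}, $N_\pm$ are birational strict Calabi--Yau manifolds of dimension $8k$. By Lemma~\ref{binomial}, $\mu_3(N_+)$ is even, while $\mu_3(N_-)\equiv\binom72=21$ is odd. On the other hand, $N_+$ is spin. By Theorem~\ref{parity} and induction, every term of a flop chain starting at $N_+$ is spin and has the same Pontryagin numbers modulo $2$ as $N_+$.
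\end{proof}

The proof shows that $[N_+]-[N_-]\in\varOmega^{SU}$ is not a sum of differences of $SU$-manifolds related by flops. So the integral $SU$-analogue of Wang's decomposition up to bordism fails as well. This is not visible in the ring $\varOmega^{SU}[\frac12]$ considered in~\cite{l-l-p18}. Indeed, $N_+$ and $N_-$ have the same complex elliptic genus~\cite{wang03}, and the kernel of this genus on $\varOmega^{SU}[\frac12]$ is the ideal of $SU$-flops \cite[Theorem~6.1]{tota00}.

\section{Dimension $24$ and higher dimensions}

Here we describe the smallest of our pairs, and use it to cover the dimensions which are not divisible by $8$.

\begin{example}\label{ex24}
Let $(a,b)=(2,5)$. Then $Y_2\subset\Gr(2,7)$ has dimension $8$, $Y_5\subset\Gr(2,13)$ has dimension $20$, and $N_\pm$ are Calabi--Yau $24$-folds. The number $\mu_3$ corresponds to the class
\[
  p_4^3-3p_4p_8+3p_{12}.
\]
Its reduction modulo $2$ is the Stiefel--Whitney number $w_8^6+w_8^2w_{16}^2+w_{24}^2$, which is $0$ on $N_+$ and $1$ on $N_-$.

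Over the locus where $\varphi$ has rank $1$, the birational map $N_+\dashrightarrow N_-$ is locally an ordinary flop with $r=2$. Over the $12$-dimensional locus where $\varphi=0$ the fibres jump to $\Gr(2,4)$, and the map is locally a family of Grassmannian flops in the sense of Donovan and Segal~\cite{do-se14}.
\end{example}

\begin{theorem}\label{alldim}
In every complex dimension $n\ge24$ there are birational Calabi--Yau manifolds which are not joined by any flop chain.
\end{theorem}
\begin{proof}
Let $N_\pm$ be as in Example~\ref{ex24}, and let $T$ be an abelian variety of dimension $g=n-24$. Then $X_\pm=N_\pm\times T$ are birational Calabi--Yau manifolds. Every term $X$ of a flop chain starting at $X_+$ is spin and has $H^1(X;\Z)\cong\Z^{2g}$. Let $\xi$ be the product of the elements of a basis of this group; it is well defined up to sign. By Theorem~\ref{parity}, the parity of
\[
  \bigl\langle(p_4^3-3p_4p_8+3p_{12})\,\xi,[X]\bigr\rangle
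\]
is constant along the chain. For $X=X_\pm$ this number equals $\mu_3(N_\pm)$ up to sign. It is even for $X_+$ and odd for $X_-$.
\end{proof}

Conjecture~\ref{conj} holds in dimension $3$, and our examples say nothing about dimensions $4$ to $23$.

\begin{question}
What is the smallest dimension in which there are $K$-equivalent projective manifolds not joined by a flop chain?
\end{question}

\end{document}
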